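# Polynomial approximation on convex bodies reduces to one variable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that best polynomial approximation in $L^p$, $0<p\le\infty$, on an arbitrary convex body in $\mathbb R^d$ is equivalent to univariate approximation along an explicit family of inscribed parabolas. In the uniform norm, inscribed ellipses may be used instead. The equivalence holds at each degree, up to factors in the degree and the error that depend only on $d$ and $p$. It yields Jackson, inverse and Bernstein inequalities on all convex bodies. The reduction extends to a class of nonconvex domains containing all $C^2$ domains.

## 1. Introduction

Let $\Pi_n$ denote the polynomials of total degree at most $n$, and let $E_n(f)_{L^p(K)}=\inf_{P\in\Pi_n}\|f-P\|_{L^p(K)}$. Throughout, $L^\infty(K)$ means $C(K)$.

On an interval, $E_n$ is characterized by the Ditzian–Totik modulus $\omega^r_\varphi$ [DT]. A basic problem is to find such a characterization on general domains in $\mathbb R^d$.

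### Previous results

Matching direct and inverse theorems are known in the following cases.

- Simple polytopes (Ditzian and Totik [DT]) and the ball (Dai and Xu [DX1]).
- All convex polytopes (Totik [T1]), using differences along chords.
- Smooth algebraic domains for $p=\infty$ (Totik [T2]), using differences along circles and segments. An unpublished extension by Totik to $C^2$ domains is reported in [DP1].
- $C^2$ domains (Dai and Prymak [DP1]). The direct theorem holds for $0<p\le\infty$ and the inverse theorem for $1\le p\le\infty$, with constants depending on the domain. Ivanov [Iv] had announced results for piecewise $C^2$ planar domains.

Tangential $L^p$ Bernstein inequalities are known on $C^2$ and $C^\alpha$ domains [DP3, DKP].

For general convex bodies, Dubiner [Du] introduced the metric used below and developed a theory based on local polynomial approximation. Dai and Prymak [DP2] proved the three estimates for this metric that we quote in Section 2. We know of no earlier characterization by differences or derivatives that has been proved on all convex bodies.

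### New results

An *ellipse* is an affine image of a circle, possibly degenerate. Approximation on an ellipse is trigonometric approximation in one variable.

**Theorem 1.** There is $C=C(d)$ such that for every convex body $K\subset\mathbb R^d$, every $f\in C(K)$ and every $n\ge1$,
$$E_{Cn}(f)_{C(K)}\le C\sup_{\text{ellipses }e\subset K}E_n(f)_{C(e)}.$$

The supremum is trivially at most $E_n(f)_{C(K)}$. There is no remainder term and no order of smoothness, so the theorem also applies to rates faster than any power of $n$.

For $L^p$ we need a measure on curves. After an affine map, $K$ is in *John position*: its largest inscribed ellipsoid is the unit ball $\mathbb B$, and hence $\mathbb B\subset K\subset d\mathbb B$. We assume this from now on.

Let $\mathcal L$ be the set of affine functions $\ell$ with $\ell\ge0$ on $K$ and $\ell(0)=1$. Write $\ell'=\ell-1$ for the linear part. Put $\delta(x)=\min_{\ell\in\mathcal L}\ell(x)$, and for $x\in\operatorname{int}K$ and $v\in\mathbb C^d$ put
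$$\|v\|_x=\max_{\ell\in\mathcal L}\frac{|\ell'(v)|}{\sqrt{\ell(x)}},\qquad D_x=\{v\in\mathbb R^d:\|v\|_x\le1\}.$$
For $K=[-1,1]$, the set $D_x$ is the interval $|v|\le\sqrt{1-|x|}$.

Let $I=[-\frac12,\frac12]$. Identify the parabola $\gamma(t)=x+tv+t^2w$ with $(x,v,w)\in\mathbb R^{3d}$, and define
$$\Gamma_\alpha=\{\gamma:\ x\in\operatorname{int}K,\ \|v\|_x\le\alpha,\ |x+w|\le\alpha\},\qquad \Gamma=\Gamma_{1/2}.$$
Every $\gamma\in\Gamma$ maps $I$ into $K$, by (3.1) below. On $\Gamma$ set
$$d\nu=\frac{dx\,dv\,dw}{\sqrt{\delta(x)}\,|D_x|},\qquad \mathcal E_n(f)_p=\big\|E_n(f\circ\gamma)_{L^p(I)}\big\|_{L^p(\nu)}.$$
For $p=\infty$ the outer norm is the supremum over $\Gamma$.

**Theorem 2 (main theorem).** Let $0<p\le\infty$. There is $C=C(d,p)$ such that for every convex body $K$ and every $f\in L^p(K)$,
$$\mathcal E_{2n}(f)_p\le C E_n(f)_{L^p(K)}\quad(n\ge0),\qquad E_{Cn}(f)_{L^p(K)}\le C\,\mathcal E_n(f)_p\quad(n\ge1).$$

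Define a modulus of smoothness on $K$ by averaging the univariate one:
$$\omega^r(f,t)_p=\big\|\omega^r_\varphi(f\circ\gamma,t)_{L^p(I)}\big\|_{L^p(\nu)}.$$

**Corollary 3.** Let $0<p\le\infty$, $r\in\mathbb N$ and $E_k=E_k(f)_{L^p(K)}$. Put $q=\min(p,2)$ if $p<\infty$, and $q=1$ if $p=\infty$. For $n\ge n_0$,
$$E_n\le C\omega^r(f,1/n)_p,\qquad \omega^r(f,1/n)_p\le \frac C{n^{r}}\Big(\sum_{k=0}^n(k+1)^{rq-1}E_k^q\Big)^{1/q}.\tag{1.1}$$
If $1<p<\infty$ and $\bar q=\max(p,2)$, the sharp Jackson inequality also holds:
$$n^{-r}\Big(\sum_{k=n_0}^nk^{r\bar q-1}E_k^{\bar q}\Big)^{1/\bar q}\le C\omega^r(f,1/n)_p.$$
Here $C$ and $n_0$ depend only on $d,p,r$.

In particular, for $0<\alpha<r$ we have $E_n=O(n^{-\alpha})$ if and only if $\omega^r(f,t)_p=O(t^\alpha)$.

There is also a description by derivatives. Put $|\nabla^rg|_K(x)=\max_{v\in D_x}|\partial_v^rg(x)|$.

**Theorem 4.** With $C$ and $n_0$ depending only on $d,p,r$,
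$$\big\||\nabla^rP|_K\big\|_{L^p(K)}\le Cn^r\|P\|_{L^p(K)}\qquad(P\in\Pi_n,\ 0<p\le\infty),$$
$$E_n(g)_{L^p(K)}\le Cn^{-r}\big\||\nabla^rg|_K\big\|_{L^p(K)}\qquad(g\in C^r(\mathbb R^d),\ 1\le p\le\infty,\ n\ge n_0).$$

By the standard argument [DL, Ch. 7], for $p\ge1$ the K-functional $\inf_g(\|f-g\|_p+t^r\||\nabla^rg|_K\|_p)$ therefore satisfies (1.1) with $q=1$.

Call a compact connected set $\Omega$ a *semiconvex domain* if near each boundary point, after a rigid motion, it has the form $\{x_d\ge g(x')\}$ with $g(x')+M|x'|^2$ convex for some $M\ge0$. This class contains all convex bodies and all compact connected $C^{1,1}$ domains.

**Theorem 5.** Theorems 1 and 2 and Corollary 3 hold on every semiconvex domain $\Omega$, with constants depending also on $\Omega$. Here $\nu$ is replaced by the measure on curves of degree at most four defined in Section 8, and $\mathcal E_{2n}$ by $\mathcal E_{4n}$.

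We make no claim about cusps or re-entrant corners.

**Chords would not suffice in Theorem 1.** On the disc, $f=\operatorname{Re}(x_1+ix_2)^N$ has $E_{N-1}(f)=1$. On a chord it is the real part of $e^{i\alpha}(\cos\phi+i\sin\phi\cos\theta)^N$. For complex $\theta$ this expression is bounded by $\cosh^N(\operatorname{Im}\theta)$, so its $k$-th Fourier coefficient is at most $e^{-k^2/2N}$. Thus the error of degree $(N-1)/C$ on every chord is exponentially small in $N$.

**Method.** We fill paraboloids inside $K$ with parabolas and obtain a polynomial of degree $O(n)$ on each paraboloid. Differences of neighbouring polynomials have controlled exponential growth in $\mathbb C^d$. A multiscale gluing theorem then joins these polynomials while keeping the degree $O(n)$.

**Conventions.** Constants $c,C$ depend only on $d,p$ and other stated parameters. We write the proofs for $p<\infty$, with $f$ Borel, finite, and zero outside $K$. For $p=\infty$, replace sums and integrals of $p$-th powers by suprema. The weights and volume factors then disappear, and each step is the same or trivial.

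## 2. Geometry and quoted facts

Define
$$\rho(x,y)=\max_{\ell\in\mathcal L}\big|\sqrt{\ell(x)}-\sqrt{\ell(y)}\big|,\qquad B(x,s)=\{y\in K:\rho(x,y)\le s\}.$$
The metric $\rho$ is continuous, and its balls are convex bodies. For $0<s\le1$ let $K_s=\{\delta\ge s^2\}=(1-s^2)K$. The definitions give, for real $v$ and $y\in K$,
$$\frac{|v|}{2d}\le\|v\|_x\le\frac{|v|}{\sqrt{\delta(x)}},\qquad \rho(y,(1-s^2)y)\le\sqrt d\,s.\tag{2.1}$$
For $x\in K_s$ and $\lambda=1+\rho(x,y)/s$ they also give
$$\|\cdot\|_x\le\lambda\|\cdot\|_y\quad(y\in\operatorname{int}K),\qquad \|y-x\|_x\le(\lambda^2-1)s\quad(y\in K),\tag{2.2}$$
$$x+sD_x\subset B(x,s)\subset x+3sD_x.\tag{2.3}$$

The metric of [DP2] lies between $\rho$ and $\sqrt d\,\rho$. Theorems 2.1–2.3 of that paper give the following, with constants depending only on $d$.

- **(F1)** $|B(x,\lambda s)|\le C\lambda^{2d}|B(x,s)|$ for $\lambda\ge1$.
- **(F2)** $|P(x)-P(y)|\le Cn\rho(x,y)\|P\|_{C(K)}$ for $P\in\Pi_n$.
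- **(F3)** For each $x\in K$ and $n$ there is $U\in\Pi_n$ with $U(x)=1$ and $0\le U(y)\le Ce^{-c\sqrt{n\rho(x,y)}}$ on $K$.

By (F1), an $s$-separated set $X$ has at most $C\lambda^{2d}$ points in a ball of radius $\lambda s$. Moreover,
$$\sum_{a\in X}\Big(1+\frac{\rho(a,y)}s\Big)^{-2d-1}\le C,\qquad\int_K\Big(1+\frac{\rho(x,y)}s\Big)^{-2d-1}dx\le C|B(y,s)|.\tag{2.4}$$

We also use the univariate Remez inequality [MT, Er]. If $n\ge16$, $T\in\Pi_{An}$, and $I_0$ is $[-\frac2n,\frac2n]$ or $[\frac12-\frac2{n^2},\frac12]$, then
$$\|T\|_{L^p(I)}\le C(A,p)\|T\|_{L^p(I\setminus I_0)}.\tag{2.5}$$

**Lemma 6.** For $y\in K$ and $s>0$, we have $\int_{B(y,s)}|D_x|^{-1}dx\le Cs^d$.

*Proof.* Let $(Q_j)$ be an orthonormal basis of $\Pi_n$ in $L^2(K)$. For $x\in K_{1/n}$, take $U$ from (F3). By (2.3) and (2.4),
$$\sum_jQ_j(x)^2\ge U(x)^2/\|U\|_2^2\ge cn^d/|D_x|.$$
Integrate, use $\dim\Pi_n\le Cn^d$, and let $n\to\infty$. This gives $\int_K|D_x|^{-1}dx\le C$.

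Apply this bound to the convex body $K^*=B(y,s)$. Let $o$ be its John centre, and let $D_x^*$ be its sets, transported from John position. By affine invariance, $\int_{K^*}|D^*_x|^{-1}dx\le C$.

For $\ell\in\mathcal L$ put $m=\min_{K^*}\ell$. Since $\sqrt\ell\le\sqrt m+2s$ on $K^*$,
$$\ell(o)-m\le4s\sqrt m+4s^2,\qquad\ell(x)-m\le\min\{4s\sqrt{\ell(x)},\ell(x)\}.$$
The function $\ell-m$ is nonnegative on $K^*$, so every $v\in D_x^*$ satisfies
$$|\ell'(v)|^2\le(\ell(o)-m)(\ell(x)-m)\le20s^2\ell(x).$$
Thus $D_x^*\subset5sD_x$, and the lemma follows. ∎

## 3. The parabolas cover $K$ evenly

For $\gamma\in\Gamma$ we have
$$\ell(\gamma(t))=(1-t^2)\ell(x)+t\ell'(v)+t^2\ell(x+w),$$
where $\frac12\le\ell(x+w)\le\frac32$ and $|\ell'(v)|\le\frac12\sqrt{\ell(x)}$. Hence, for $t\in I$,
$$\tfrac12\ell(x)+\tfrac14t^2\le\ell(\gamma(t))\le2\ell(x)+2t^2,\qquad\rho(x,\gamma(t))\le C|t|.\tag{3.1}$$
Write $\gamma^h(t)=\gamma(t+h)$.

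**Lemma 7.** For nonnegative Borel functions $G$ and $g$,
$$\int_{\Gamma_{1/4}}G(\gamma)\frac{dx\,dv\,dw}{|D_x|}\le C\int_\Gamma\int_{-1/4}^{1/4}G(\gamma^h)\,dh\,d\nu,\tag{3.2}$$
$$c\int_Kg\le\int_\Gamma\int_Ig(\gamma(t))\,dt\,d\nu\le C\int_Kg.\tag{3.3}$$

*Proof.* The map $\gamma\mapsto\gamma^h$ preserves Lebesgue measure on $\mathbb R^{3d}$. Let $\gamma\in\Gamma_{1/4}$ and $|h|\le c\sqrt{\delta(x)}$ with $c$ small. By (2.1) and (3.1), $\gamma^{-h}\in\Gamma$, and the densities of $\nu$ at $\gamma$ and $\gamma^{-h}$ are comparable. The left side of (3.2) is a constant multiple of
$$\int_{\Gamma_{1/4}}\int_{|h|\le c\sqrt{\delta(x)}}G(\gamma)\,dh\,d\nu.$$
Taking $\gamma^{-h}$ as the new variable proves (3.2). The choice $G(\gamma)=g(\gamma(0))$ gives the lower bound in (3.3).

For the upper bound, replace $w$ by $z=x+w$ and $v$ by $y=\gamma(t)$. It suffices to bound, for fixed $y$ and $z$,
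$$\iint\frac{dt\,dx}{|t|^d\sqrt{\delta(x)}\,|D_x|},$$
taken over those $(x,t)$ for which the corresponding curve is in $\Gamma$. Put $h=\sqrt{\delta(y)}$. By (3.1), $h^2\asymp\delta(x)+t^2$ and $x\in B(y,C|t|)$.

Where $t^2\le\delta(x)$, we have $\delta(x)\asymp h^2$ and $|t|\le Ch$. By Lemma 6 this part is at most $Ch^{-1}\int_{|t|\le Ch}dt\le C$.

Where $t^2>\delta(x)$, we have $|t|\asymp h$. Fix $x$ and choose $\ell$ with $\ell(x)=\delta(x)$. Then
$$|\ell(y)-t^2\ell(z)|\le Ch\sqrt{\delta(x)}.$$
Since $\ell(z)\ge\frac12$, this confines $t$ to a set of measure at most $C\sqrt{\delta(x)}$. So this part is at most $Ch^{-d}\int_{B(y,Ch)}|D_x|^{-1}dx\le C$. ∎

If $P\in\Pi_n$, then $P\circ\gamma\in\Pi_{2n}$. Thus (3.3) with $g=|f-P|^p$ proves the first inequality of Theorem 2.

## 4. Gluing polynomials of high degree

**Lemma 8.** There is $R=R(d)\ge1$ with the following property. Let $0<s\le1$ and $m\in\mathbb N$, and let $X$ be a maximal $s$-separated subset of $K_s$. Then there are $\phi_a\in\Pi_{Cm/s}$, $a\in X$, such that for $y\in K$,
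$$0\le\phi_a(y)\le\Big(\frac{Rs}{\rho(a,y)}\Big)^m,\qquad1-e^{-m}\le\sum_a\phi_a(y)\le1.$$

*Proof.* For each $a$, take $U_a$ from (F3) with degree $\lfloor c/s\rfloor$. If this degree is zero, take $U_a=1$. By (2.1), each $y\in K$ is within $(1+\sqrt d)s$ of $X$. So for small $c$, (F2) gives $\max_aU_a(y)\ge\frac12$. By (2.4), $\sum_aU_a\le C$. After dividing by a constant we have, on $K$,
$$\sum_aU_a\le1,\qquad\max_aU_a\ge2\theta,\qquad\theta=\theta(d)\in(0,\tfrac12].$$

Order $X$ and make $M=\lceil m/\theta^2\rceil$ independent draws. Each draw gives $a$ with probability $U_a(y)$, and a blank with the remaining probability. Let $\phi_a(y)$ be the probability that $a$ is the least element of $X$ drawn at least $\theta M$ times. This is a polynomial in $y$ of degree at most $Cm/s$.

By Hoeffding's inequality, $1-e^{-2\theta^2M}\le\sum_a\phi_a\le1$. Also, for suitable $R$,
$$\phi_a(y)\le(2U_a(y)^\theta)^M\le(Rs/\rho(a,y))^M.$$
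Since $\phi_a\le1$ and $M\ge m$, the lemma follows. ∎

**Proposition 9 (gluing).** Let $0<\eta\le\frac12$, $A\ge1$ and $n=2^J$. Let $X$ be a maximal $\eta/n$-separated subset of $K_{1/n}$, and put $B_a=B(a,\eta/n)$. Suppose $P_a\in\Pi_{An}$ and $\varepsilon_a\ge0$ satisfy
$$|P_a(\zeta)-P_b(\zeta)|\le\varepsilon_ae^{An\|\zeta-a\|_a}\qquad(\zeta\in\mathbb C^d)\tag{4.1}$$
whenever $a,b\in X$ and $B_a\cap B_b\ne\emptyset$. Then there is $Q\in\Pi_{Cn}$ such that
$$\sum_{a\in X}\int_{B_a}|Q-P_a|^p\le C\sum_{a\in X}|B_a|\varepsilon_a^p,\qquad C=C(d,p,\eta,A).$$

*Proof.* Fix an integer $\kappa\ge(2d+1)/p$ and set
$$\varepsilon^*(y)=\max_{a\in X}\varepsilon_a(1+n\rho(a,y))^{-\kappa}.$$
By (2.4), $\int_K(\varepsilon^*)^p\le C\sum|B_a|\varepsilon_a^p$. The $B_a$ have bounded overlap. So it suffices to find $Q$ with $|Q-P_a|\le C\varepsilon^*$ on each $B_a$.

Put $L=3R$ and $\Lambda=2(1+2L)^2$. For $x\in K_{1/n}\setminus X$, put $P_x=P_a$ for some $a$ with $x\in B_a$.

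*Step 1: comparison at larger scales.* Let $1/n\le s\le1$ and $x,x'\in K_s$ with $\rho(x,x')\le\Lambda s$. We claim that, for a constant $A_0$,
$$|P_x(\zeta)-P_{x'}(\zeta)|\le\varepsilon^*(x)e^{A_0ns}\quad\text{if }\|\zeta-x\|_x\le\Lambda s.\tag{4.2}$$

The segment $[x,x']$ lies in $K_s\cap B(x,\Lambda s)$ and is covered by the closed balls $B_a$. By connectedness, the balls assigned to $x$ and $x'$ are joined by a chain of distinct balls, each meeting the segment and the next ball.

Every centre $a$ in the chain lies in $K_{s/2}\cap B(x,(\Lambda+1)s)$. There are therefore at most $C(ns)^{2d}$ of them, and each has $\varepsilon_a\le C(ns)^\kappa\varepsilon^*(x)$. By (2.2), $\|\zeta-a\|_a\le Cs$. Summing (4.1) along the chain proves (4.2).

*Step 2: definition of $Q$.* For $0\le k\le J$ put $s_k=2^{-k}$ and $N_k=ns_k$. Let $X_k$ be a maximal $s_k$-separated subset of $K_{s_k}$. Note that $X_0=\{0\}$.

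Let $A_1,A_2$ be large integers, chosen below. Take $\phi_a^k$, $a\in X_k$, from Lemma 8 with $s=s_k$ and $m=A_2N_k$. These polynomials have degree at most $CA_2n$. Write $\mathcal T_a^m$ for the Taylor polynomial of degree $m$ at $a$, and define
$$Q=P_0+\sum_{k=1}^JQ_k,\qquad Q_k=\sum_{\substack{a\in X_{k-1},\ b\in X_k\\ \rho(a,b)\le3Ls_k}}\phi_a^{k-1}\phi_b^k\,\mathcal T_a^{A_1N_k}(P_b-P_a).$$
Then $\deg Q\le(CA_2+A)n$.

*Step 3: telescoping.* In this step, constants do not depend on $A_1,A_2$. Fix $y\in K$, and call $a\in X_k$ *near* if $\rho(a,y)\le Ls_k$. Set
$$S_k=\sum_{a\text{ near}}\phi^k_a(y),\qquad H_k=S_k^{-1}\sum_{a\text{ near}}\phi_a^k(y)P_a(y).$$
By Lemma 8 and (2.4), $0\le1-S_k\le Ce^{-A_2N_k}\le\frac12$ when $A_2$ is large.

Fix $k\ge1$ and put $G=\varepsilon^*(y)e^{(A_0+\kappa)N_k}$. For a pair $(a,b)$ occurring in $Q_k$, put $\lambda=1+\rho(a,y)/s_k$. Then
$$\varepsilon^*(a)\le(N_k\lambda)^\kappa\varepsilon^*(y),\qquad\|y-a\|_a\le\lambda^2s_k.$$
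Apply (4.2) and Cauchy's estimate on the complex line through $a$ and $y$. The term of degree $j$ in the Taylor expansion of $P_b-P_a$ at $a$, evaluated at $y$, has modulus at most
$$G\lambda^\kappa(\lambda^2/\Lambda)^j.\tag{4.3}$$

Every pair of near points occurs in $Q_k$ and has $\lambda^2/\Lambda\le\frac12$. For such a pair, $|P_b(y)-P_a(y)|\le CG$, and the Taylor remainder is at most $CG2^{-A_1N_k}$. In particular $|H_k-H_{k-1}|\le CG$. The near pairs therefore contribute to $Q_k(y)$ the amount
$$S_{k-1}S_k(H_k-H_{k-1})+O(G2^{-A_1N_k})=H_k-H_{k-1}+O\big(G2^{-A_1N_k}+Ge^{-A_2N_k}\big).$$

For any other pair,
$$\phi_a^{k-1}(y)\phi_b^k(y)\le\min(1/3,L/\lambda)^{A_2N_k}.$$
If $a$ is not near, this follows from the bound for $\phi_a^{k-1}$. If $a$ is near, it follows from the bound for $\phi_b^k$ and $\lambda\le3L$.

By (4.3), the Taylor polynomial of such a pair is at most $2G\lambda^{\kappa+2A_1N_k}$ at $y$. Put $j_k=\kappa+2A_1N_k+2d+1$, and require $A_2N_k\ge j_k$. Each $a$ has boundedly many partners $b$. So by (2.4) these pairs contribute at most $CG\,3^{-A_2N_k}(3L)^{j_k}$.

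Choose first $A_1$ and then $A_2$ large. We obtain
$$|Q_k(y)-(H_k-H_{k-1})|\le C\varepsilon^*(y)e^{-N_k}.$$
Since $H_0=P_0(y)$ and $N_k=2^{J-k}$, summation gives $|Q(y)-H_J|\le C\varepsilon^*(y)$.

Finally, let $y\in B_a$ with $a\in X$. Apply (4.2) with $s=1/n$, $x=a$ and $x'$ a near point of $X_J$. This gives $|H_J-P_a(y)|\le C\varepsilon^*(y)$. ∎

## 5. From parabolas to local polynomials

### 5.1 Two estimates on a cube

Let $0<\tau\le1$ and $\kappa\ge2$, and put $W(\theta)=(1+n|\sin\theta|)^{-\kappa}$. Let $\mu=\mu_{\tau,\kappa}$ be the image of the measure $nW(\theta)d\theta$ on the circle under $\theta\mapsto\tau\sin\theta$. Then
$$\int(1+n|t|)^{\kappa-2}d\mu\le C,\qquad d\mu\ge cn(1+n|t|)^{-\kappa}dt\ \text{ on }[-\tau,\tau].\tag{5.1}$$
Also $W(\theta)\le W(\theta')(1+n|\theta-\theta'|)^\kappa$, with distance measured on the circle. Constants in the next lemma may depend on $\tau,\kappa,A$.

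**Lemma 10.** (a) Let $F$ be a Borel function on $[-\tau,\tau]^d$. There is $T\in\Pi_{2dn}$ with
$$\|F-T\|^p_{L^p(\mu^d)}\le C\sum_{i=1}^d\int_{\{u_i=0\}}E_n\big(t\mapsto F(u+te_i)\big)^p_{L^p(\mu)}\,d\mu^{d-1}(u).$$

(b) If $T\in\Pi_{An}$, then $|T(u)|\le Ce^{Cn|u|}\|T\|_{L^p(\mu^d)}$ for all $u\in\mathbb C^d$.

*Proof.* (a) We use randomly shifted sampling operators, an idea of Runovskii [Ru]. Fix a smooth even function $\psi$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. The kernel $k_n(\theta)=\sum_j\psi(j/n)e^{ij\theta}$ satisfies $|k_n(\theta)|\le C_Nn(1+n|\theta|)^{-N}$ for every $N$. Put
$$L^\lambda G(\theta)=\frac1{4n}\sum_{j=1}^{4n}G(\theta_j)k_n(\theta-\theta_j),\qquad\theta_j=\lambda+\frac{\pi j}{2n}.$$
This operator reproduces trigonometric polynomials of degree $n$. The kernel bound gives
$$|L^\lambda G(\theta)|^p\le C\sum_j|G(\theta_j)|^p(1+n|\theta-\theta_j|)^{-\kappa-2}.$$
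Integrate against $W$ and average over $\lambda\in[0,2\pi]$. With norms taken in $L^p(W)$, we get $\mathbb E\|L^\lambda G\|^p\le C\|G\|^p$. Consequently $\mathbb E\|G-L^\lambda G\|^p\le C\|G-S\|^p$ for every trigonometric polynomial $S$ of degree $n$.

Let $G=F(\tau\sin\theta_1,\dots,\tau\sin\theta_d)$, and let $L_i$ act in $\theta_i$, with independent shifts. Apply the two bounds to
$$G-L_1\cdots L_dG=\sum_iL_1\cdots L_{i-1}(G-L_iG).$$
For some choice of shifts, $L_1\cdots L_dG$ has the required error. Average it over the reflections $\theta_i\mapsto\pi-\theta_i$, which preserve $G$ and $W$. The result is a polynomial in the variables $\sin\theta_i$.

(b) By iteration it suffices to treat $d=1$, with complex coefficients. Write $u=\tau\sin(\alpha+i\beta)$ with $|\alpha|+|\beta|\le C|u|$. For an integer $N\ge\kappa/p$ put
$$G(\theta)=T(\tau\sin\theta)\Big(\frac1{2n+1}\sum_{|j|\le n}e^{ij(\theta-\alpha)}\Big)^N.$$
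The second factor is at least $1$ at $\alpha+i\beta$. For real $\theta$, its $p$-th power has modulus at most $CW(\theta)/W(\alpha)$. Since $G$ has degree $O(n)$, the trigonometric inequalities of Bernstein and Nikolskii give
$$|T(u)|^p\le e^{Cn|\beta|}\|G\|_\infty^p\le Ce^{Cn|\beta|}n\|G\|_p^p\le Ce^{Cn|u|}\|T\|^p_{L^p(\mu)}.\qquad∎$$

### 5.2 Paraboloids filled with good parabolas

We fix small constants $\tau,\beta,\eta$, in this order, depending only on $d$. Put $\kappa=d^2+2$ and $\mu=\mu_{\tau,\kappa}$.

Let $\mathcal F_x$ be the set of $d\times d$ matrices $V$ with columns $v_i\in\beta D_x$ and $|\det V|\ge c_0\beta^d|D_x|$. By John's theorem we can choose $c_0(d)>0$ so that $\mathcal F_x$ has at least half the measure of $(\beta D_x)^d$. Cramer's rule gives
$$|V^{-1}\zeta|\le C\|\zeta\|_x\qquad(V\in\mathcal F_x,\ \zeta\in\mathbb C^d).\tag{5.2}$$
For small $\beta$ we also have $\|Vu\|_x\le|u|/2$.

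For $z$ in the annulus $Z=\{\frac1{16}\le|z|\le\frac18\}$, put
$$w(x)=z-x\ \text{ if }|z-x|\ge\tfrac1{16},\qquad w(x)=-z-x\ \text{ otherwise}.$$
Thus $|w(x)|\ge\frac1{16}$ and $|x+w(x)|\le\frac18$. For $x\in K_{1/(2n)}$ and $V\in\mathcal F_x$, define
$$\Psi(u)=x+Vu+|u|^2w(x),\qquad u\in[-\tau,\tau]^d.$$
Applying (3.1) with $t=|u|$ and $v=Vu/|u|$ gives
$$\tfrac12\ell(x)\le\ell(\Psi(u))\le8(1+n|u|)^2\ell(x).\tag{5.3}$$

If $u_i=0$, the curve $t\mapsto\Psi(u+te_i)$ is the parabola $(\Psi(u),v_i,w(x))$. For small $\tau$ and $\beta$ it belongs to $\Gamma_{1/4}$. Put $e(\gamma)=E_n(f\circ\gamma)_{L^p(\mu)}$ and
$$\varepsilon(x,V)^p=\sum_i\int_{\{u_i=0\}}e(\Psi(u),v_i,w(x))^p\,d\mu^{d-1}(u).$$

**Lemma 11.** There is $z\in Z$ such that
$$\int_{K_{1/(2n)}}\frac1{|\mathcal F_x|}\int_{\mathcal F_x}\varepsilon(x,V)^p\,dV\,dx\le C\mathcal E_n(f)_p^p.$$

*Proof.* Take $\tau\le\frac14$. For $\gamma\in\Gamma$ and univariate $T\in\Pi_n$,
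$$\int_{-1/4}^{1/4}e(\gamma^h)^pdh\le\int\!\!\int_{-1/4}^{1/4}|(f\circ\gamma-T)(t+h)|^pdh\,d\mu(t)\le C\|f\circ\gamma-T\|^p_{L^p(I)}.$$
Hence (3.2) gives
$$\int_{\Gamma_{1/4}}e(y,v,w)^p\,\frac{dy\,dv\,dw}{|D_y|}\le C\mathcal E_n(f)^p_p.\tag{5.4}$$

Integrate the left side of the lemma over $z\in Z$, and fix $i$ and $u$. For fixed $x$, the map $z\mapsto w(x)$ is piecewise isometric and at most two-to-one, so we may integrate in $w$ instead.

For fixed $V$ and $w$, substitute $y=x+Vu+|u|^2w$ for $x$. This is a translation. By (5.3), all columns of $V$ lie in $\frac14D_y$, and
$$|\mathcal F_x|^{-1}\le C|D_x|^{-d}\le C(1+n|u|)^{d^2}|D_y|^{-d}.$$
Integrating out the columns $v_j$, $j\ne i$, leaves at most $C(1+n|u|)^{d^2}$ times the integral in (5.4). By (5.1), this factor has bounded integral in $u$. So the bound holds on average over $z$. ∎

Fix this $z$ from now on.

**Lemma 12.** Put $\kappa_1=d\kappa+1$. For each $x\in K_{1/(2n)}$ and $V\in\mathcal F_x$ there is $P_{x,V}\in\Pi_{Cn}$ such that, for $0<s\le\tau/2$,
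$$\int_{\Psi(s\mathbb B)}|f-P_{x,V}|^p\le Cn^{-d}|D_x|(1+ns)^{\kappa_1}\varepsilon(x,V)^p.$$

*Proof.* Put $F=f\circ\Psi$. Lemma 10(a) and (5.1) give $T\in\Pi_{2dn}$ with
$$\int_{|u|\le\tau}|F-T|^p(1+n|u|)^{-d\kappa}du\le Cn^{-d}\varepsilon(x,V)^p.\tag{5.5}$$
We must convert $T$ into a polynomial in $\Psi(u)$.

Put $\xi=V^{-1}w(x)$, so that $\Psi(u)=x+V(u+|u|^2\xi)$. By (2.1), (5.2) and $|V\xi|\ge\frac1{16}$, for small $\beta$ we have
$$2/\tau\le|\xi|\le C_1n.\tag{5.6}$$
Define
$$\sigma(u)=\frac{1+2u\cdot\xi}{2|\xi|},\qquad u^*=u-2\sigma(u)\frac\xi{|\xi|}.$$
Thus $u^*$ is the reflection of $u$ in the hyperplane $\sigma=0$. A calculation gives $|u^*|^2=|u|^2+2\sigma(u)/|\xi|$, and hence $\Psi(u^*)=\Psi(u)$. Also $|u^*|\le|u|+1/|\xi|\le|u|+\tau/2$.

Let $y=u+|u|^2\xi$, and let $\perp$ denote projection orthogonal to $\xi$. Then
$$u^\perp=y^\perp,\qquad\sigma(u)^2=\frac{1+4y\cdot\xi}{4|\xi|^2}-|y^\perp|^2.$$
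A reflection-invariant polynomial is a polynomial in $u^\perp$ and $\sigma^2$. It therefore equals $P\circ\Psi$ for a polynomial $P$ of no larger degree.

Choose a univariate $\chi\in\Pi_{Cn}$ such that $0\le\chi\le1$ on $[-1,1]$ and
$$\chi(t)+\chi(-t)=1,\qquad\chi(-t)^p\le C(1+nt)^{-d\kappa}\quad(0\le t\le1).$$
For example, normalize $\int_{-1}^t(\cos((2n+1)\arccos h)/h)^{2N}dh$ to equal $1$ at $t=1$, with $N$ large and fixed. Define $P=P_{x,V}$ by the invariant expression
$$P(\Psi(u))=\chi(\sigma(u))T(u)+\chi(-\sigma(u))T(u^*).$$

Suppose $|u|\le s$ and $\sigma(u)\ge0$. Then $\sigma(u)\le1$, and since $F(u^*)=F(u)$,
$$|F-P\circ\Psi|^p(u)\le C|F-T|^p(u)+C(1+n\sigma(u))^{-d\kappa}|F-T|^p(u^*).$$
Moreover $1+n|u^*|\le2(1+ns)(1+n\sigma(u))$. So (5.5) yields
$$\int_{|u|\le s,\ \sigma\ge0}|F-P\circ\Psi|^pdu\le Cn^{-d}(1+ns)^{d\kappa}\varepsilon(x,V)^p.$$
This region maps onto $\Psi(s\mathbb B)$, because $|u^*|\le|u|$ when $\sigma(u)\le0$. On it,
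$$|\det D\Psi|=|\det V|\,|1+2u\cdot\xi|\le C|D_x|(1+ns).$$
A change of variables finishes the proof. ∎

### 5.3 Comparing neighbouring polynomials

For $a\in K_{1/n}$ and $0\le s\le\eta$, define
$$Y_a(s)=a+s^2w(a)+3\eta(s+1/n)D_a,$$
$$[g]_a^p=\sup_{0\le s\le\eta}\frac{n^d}{|D_a|(1+ns)^{\kappa_1}}\int_{Y_a(s)}|g|^p.$$

**Lemma 13.** For sufficiently small $\eta=\eta(d)$ the following hold.

(a) If $\rho(x,a)\le3\eta/n$ and $V\in\mathcal F_x$, then $[f-P_{x,V}]_a\le C\varepsilon(x,V)$.

(b) If $g\in\Pi_{An}$, then $|g(\zeta)|\le C[g]_a\,e^{Cn\|\zeta-a\|_a}$ for all $\zeta\in\mathbb C^d$, with $C=C(d,p,A)$.

*Proof.* (a) Take $\eta\le\frac16$. Then $x\in K_{1/(2n)}$. By (2.2), the norms at $x$ and $a$ are comparable and $\|x-a\|_a\le9\eta/n$.

We also have $\|w(a)-w(x)\|_x\le C$. Indeed, this difference is $x-a$ or $x-a\pm2z$. The second case occurs only when $x$ or $a$ lies in $\frac3{16}\mathbb B$, and then (2.1) applies.

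So by (5.2), every $y\in Y_a(s)$ satisfies
$$V^{-1}(y-x)=u_0+s^2\xi,\qquad|u_0|\le C_2\eta(s+1/n),$$
where $\xi=V^{-1}w(x)$ and $C_2$ does not depend on $\eta$. The point $u=u_0+\lambda\xi$ solves $\Psi(u)=y$ provided that
$$\lambda+|u_0+\lambda\xi|^2=s^2.$$
There are two cases.

- If $|u_0|\le s$, there is a solution $\lambda\in[0,s^2]$ by continuity, and then $|u|\le s$.
- If $|u_0|>s$, then for small $\eta$ we have $|u_0|\le2C_2\eta/n$, and $|u_0||\xi|\le\frac14$ by (5.6). The left side exceeds $s^2$ at $\lambda=0$ and is at most $0$ at $\lambda=-4|u_0|^2$. So there is a solution with $|u|\le2|u_0|$.

Thus $Y_a(s)\subset\Psi(s'\mathbb B)$ with $s'=\max(s,4C_2\eta/n)$. For small $\eta$ we have $s'\le\tau/2$, and Lemma 12 gives (a).

(b) Fix $V\in\mathcal F_a$. For $h\in\eta n^{-1}D_a$ put
$$\Psi_h(u)=a+h+\eta Vu+(u\cdot u)w(a),$$
where the dot product is bilinear on $\mathbb C^d$. For real $u$ with $|u|\le\eta$ we have $\Psi_h(u)\in Y_a(|u|)$. Hence the average of $|g(\Psi_h(u))|^p$ over $h$ is at most $C(1+n|u|)^{\kappa_1}[g]_a^p$.

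Integrate in $u$ against $\tilde\mu^d$, where $\tilde\mu=\mu_{\eta/\sqrt d,\,\kappa_1+2}$. By (5.1), some $h$ has $\|g\circ\Psi_h\|_{L^p(\tilde\mu^d)}\le C[g]_a$. Lemma 10(b) then gives
$$|g(\Psi_h(u))|\le C[g]_ae^{Cn|u|}\qquad(u\in\mathbb C^d).$$

Given $\zeta$, put $u_0=(\eta V)^{-1}(\zeta-a-h)$ and $\xi=(\eta V)^{-1}w(a)$. The vector $\xi$ is real and nonzero. The point $u=u_0+\lambda\xi$ solves $\Psi_h(u)=\zeta$ provided that
$$|\xi|^2\lambda^2+(1+2u_0\cdot\xi)\lambda+u_0\cdot u_0=0.$$
The product of the roots is $u_0\cdot u_0/|\xi|^2$, so one root has $|\lambda||\xi|\le|u_0|$. For this root, $|u|\le2|u_0|\le C(\|\zeta-a\|_a+1/n)$. ∎

## 6. Proof of Theorem 2

It remains to prove the second inequality. By monotonicity we may assume that $n\ge16$ is a power of two. Take $X$ and $B_a$ as in Proposition 9, with $\eta$ from Lemma 13.

The balls $B_a$ lie in $K_{1/(2n)}$ and have bounded overlap. By Lemma 11 we can choose $x_a\in B_a$ and $V_a\in\mathcal F_{x_a}$ with
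$$\sum_a|B_a|\,\varepsilon(x_a,V_a)^p\le C\mathcal E_n(f)_p^p.$$
Put $P_a=P_{x_a,V_a}$. By (2.3), $B_a\subset Y_a(0)$ and $|B_a|\asymp n^{-d}|D_a|$. So Lemma 13(a) gives
$$\sum_a\int_{B_a}|f-P_a|^p\le C\mathcal E_n(f)^p_p.$$

If $B_a$ meets $B_b$, then $\rho(x_b,a)\le3\eta/n$. Lemma 13(a) therefore gives
$$[P_a-P_b]_a\le C\varepsilon(x_a,V_a)+C\varepsilon(x_b,V_b).$$
By Lemma 13(b), condition (4.1) holds with
$$\varepsilon_a=C\max\{\varepsilon(x_b,V_b):B_b\cap B_a\ne\emptyset\}.$$
Each ball meets boundedly many others, and these have comparable volume. Proposition 9 thus provides $Q\in\Pi_{Cn}$ with
$$\|f-Q\|_{L^p(K_{1/n})}\le C\mathcal E_n(f)_p.$$

Only the boundary layer is left. By (3.1), $\gamma(t)\in K_{1/n}$ for $t\in I\setminus I_0$, where $I_0=[-\frac2n,\frac2n]$. Apply (2.5) to $Q\circ\gamma-T$, where $T\in\Pi_n$ is a best approximant to $f\circ\gamma$. This gives
$$\|(f-Q)\circ\gamma\|^p_{L^p(I)}\le CE_n(f\circ\gamma)^p_{L^p(I)}+C\|(f-Q)\circ\gamma\|^p_{L^p(I\setminus I_0)}.$$
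Integrate against $\nu$ and use both sides of (3.3):
$$\|f-Q\|^p_{L^p(K)}\le C\mathcal E_n(f)_p^p+C\|f-Q\|^p_{L^p(K_{1/n})}\le C\mathcal E_n(f)^p_p.\qquad∎$$

## 7. Ellipses, moduli and derivatives

**Proof of Theorem 1.** Inscribed ellipses were used for Bernstein inequalities by Sarantopoulos [Sa]. Here we use them for the direct estimate.

Let $\varepsilon$ be the supremum in the theorem, and fix $\gamma=(x,v,w)\in\Gamma$. On the unit disc define
$$\psi(\omega_1,\omega_2)=x+\omega_1v+\lambda w,\qquad\lambda=(1-\omega_2)/2.$$
Since $\omega_1^2\le4\lambda(1-\lambda)$, every $\ell\in\mathcal L$ satisfies
$$\ell(\psi)\ge(1-\lambda)\ell(x)+\lambda/2-\sqrt{\lambda(1-\lambda)\ell(x)}\ge0.$$
So $\psi$ maps the disc into $K$. For $t\in I$, the point $(t,1-2t^2)$ lies in the disc and is mapped to $\gamma(t)$.

Put $F(\omega)=f(\psi(\omega_1,\omega_2))$ on the sphere $S^2$. Great circles map to ellipses in $K$. So on each great circle, $F$ is within $\varepsilon$ of a trigonometric polynomial of degree $n$.

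There is a univariate $k\in\Pi_{2n}$ such that $\mathcal VF(\omega)=\int_{S^2}F(\omega')k(\omega\cdot\omega')d\omega'$ reproduces $\Pi_n$ and $\int|k(\omega\cdot\omega')|d\omega'\le C$ [DX2, §2.6]. In polar coordinates, $\mathcal VF(\omega)$ is the average over unit vectors $\xi\perp\omega$ of
$$\pi\int_{-\pi}^\pi F(\omega\cos\theta+\xi\sin\theta)\,k(\cos\theta)|\sin\theta|\,d\theta.$$
This functional on the circle has norm at most $C$. It sends each trigonometric polynomial of degree $n$ to its value at $0$, because the odd part integrates to zero and the even part is a polynomial in $\cos\theta$. Hence $|F-\mathcal VF|\le C\varepsilon$.

Since $\mathcal VF$ is even in $\omega_3$, it is a polynomial of degree at most $2n$ in $(\omega_1,\omega_2)$. Therefore $E_{4n}(f\circ\gamma)_{C(I)}\le C\varepsilon$ for all $\gamma\in\Gamma$. Apply Theorem 2. ∎

**Proof of Corollary 3.** On an interval, all three inequalities are known with $n_0=r$. They are due to Ditzian–Totik, DeVore–Leviatan–Yu, Totik, Ditzian–Jiang–Leviatan and Dai–Ditzian–Tikhonov; see [Di, (2.6), (2.9), (6.1), (6.6)] and the accompanying text. Also $\omega^r_\varphi(g,2t)_p\le C\omega_\varphi^r(g,t)_p$ [DT, DHI].

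Apply these inequalities to $f\circ\gamma$ and take $L^p(\nu)$ quasi-norms. Since $q\le p\le\bar q$, Minkowski's inequality gives the three assertions with $\mathcal E_k(f)_p$ in place of $E_k$. Theorem 2 and the doubling of the modulus convert them to the stated form. ∎

**Proof of Theorem 4.** For fixed $x$ and $w$, the quantity $(P\circ\gamma)^{(r)}(0)$ is a polynomial in $v$ of degree at most $r$. Its homogeneous part of degree $r$ is $\partial_v^rP(x)$. John's theorem for $D_x$ and equivalence of quasi-norms on $\Pi_r$ give
$$|\nabla^rP|_K(x)^p\le\frac C{|D_x|}\int_{D_x/4}|(P\circ\gamma)^{(r)}(0)|^pdv.$$
Integrate in $x$ and $w$. Then apply (3.2), the univariate Bernstein inequality $\|T^{(r)}\|_{L^p(I/2)}\le Cn^r\|T\|_{L^p(I)}$ for $T\in\Pi_{2n}$, and (3.3). This proves the first assertion.

For the second, it suffices to find an approximant of degree $Cn$ when $n\ge\max(16,r)$ is a power of two. Take $X$ as in Proposition 9 with $\eta=\frac18$, and put $W_a=B(a,\frac1{2n})$. For $x\in W_a$, the norms at $x$ and $a$ are comparable. Normalize $W_a$ affinely, using (2.3). The Bramble–Hilbert lemma then gives $P_a\in\Pi_{r-1}$ with
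$$\|g-P_a\|_{L^p(W_a)}\le Cn^{-r}\big\||\nabla^rg|_K\big\|_{L^p(W_a)}.$$

If $B_a$ meets $B_b$, then $W_a\cap W_b\supset a+\frac1{4n}D_a$. Equivalence of norms on $\Pi_{r-1}$ gives (4.1) with
$$\varepsilon_a=C|B_a|^{-1/p}\max_{b:\,B_b\cap B_a\ne\emptyset}\|P_a-P_b\|_{L^p(W_a\cap W_b)}.$$
The $W_a$ have bounded overlap. So Proposition 9 gives $Q\in\Pi_{Cn}$ with the required error on $K_{1/n}$.

For $y\in\partial K$ put $g_y(t)=g(ty)$ on $[\frac12,1]$. Since $\delta(ty)=1-t$, (2.1) gives
$$(1-t)^{r/2}|g_y^{(r)}(t)|\le C|\nabla^rg|_K(ty).$$
By [DT], $E_n(g_y)_p\le Cn^{-r}\|(1-t)^{r/2}g_y^{(r)}\|_p$. As in Section 6, (2.5) extends the bound for $g-Q$ on this ray from $[\frac12,1-n^{-2}]$ to $[\frac12,1]$. Integrating over the rays finishes the proof. ∎

## 8. Proof of Theorem 5

**Local models.** Place a boundary point at $0$, with $\Omega=\{x_d\ge g(x')\}$ nearby. The function $G=g+M|x'|^2$ is convex, and $|G(x')|\le L|x'|$ near $0$ for some $L$. For small $h>0$ put
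$$K=\{|x'|\le h,\ G(x')\le x_d\le(L+1)h\},\qquad\Phi(x)=(x',x_d-M|x'|^2).$$
Then $\Phi(K)$ is a neighbourhood of $0$ in $\Omega$. Both $\Phi$ and $\Phi^{-1}$ are quadratic and preserve volume.

The convex body $K$ has diameter at most $Ch$ and contains a ball of radius $h/2$. Transport its family $\Gamma$ and measure $\nu$ from John position. By (2.1) and (3.1), its curves satisfy
$$|\gamma(t)-\gamma(0)|\le Ch|t|,\qquad\gamma(t)+cht^2\mathbb B\subset K,$$
with constants independent of $h$.

Let $\mathbb E$ denote averaging against any probability measure on $I$. By convexity, $K$ contains the ball of radius $ch\,\mathbb Et^2$ about $\mathbb E\gamma$. Also
$$|\Phi^{-1}(\mathbb E\,\Phi(\gamma))-\mathbb E\gamma|\le M\,\mathbb E|\gamma-\mathbb E\gamma|^2\le Ch^2\,\mathbb Et^2.$$
So for small $h$,
$$\operatorname{conv}\Phi(\gamma(I))\subset\Phi(K)\subset\Omega\qquad(\gamma\in\Gamma).\tag{8.1}$$
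At an interior point, take $K$ to be a small cube and $\Phi$ the identity.

By compactness, finitely many such sets $\Omega_i=\Phi_i(K_i)$, $1\le i\le N$, have relative interiors covering $\Omega$. Define $\nu$ for $\Omega$ as the sum of the images of the measures of the $K_i$ under $\gamma\mapsto\Phi_i\circ\gamma$.

Then (3.3) holds on $\Omega$, so $\mathcal E_{4n}(f)_p\le CE_n(f)_{L^p(\Omega)}$. Theorem 2 applied to $f\circ\Phi_i$ gives $E_{Cn}(f)_{L^p(\Omega_i)}\le C\mathcal E_n(f)_p$.

**Patching.** Following the finite patching argument of [T1, DP1], we show that
$$E_{Cn}(f)_{L^p(\Omega)}\le C\varepsilon,\qquad\varepsilon=\sum_iE_n(f)_{L^p(\Omega_i)}.\tag{8.2}$$
Let $P_i\in\Pi_n$ be best approximants on $\Omega_i$. Two sets $\Omega_i$ whose relative interiors meet share a ball. Connectedness and the inequalities of Nikolskii and Chebyshev therefore give a constant $A$ with $|P_i-P_j|\le\varepsilon e^{An}$ on $\Omega$ for all $i,j$.

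Choose compact sets $F_i$ in the relative interiors of the $\Omega_i$ that still cover $\Omega$. By the Weierstrass theorem there are polynomials $g_i:\Omega\to[0,1]$ with $g_i\ge\frac34$ on $F_i$ and $g_i\le\frac14$ on $\Omega\setminus\Omega_i$. With $m=\lceil8An\rceil$, put
$$R_i=\sum_{k>m/2}\binom mkg_i^k(1-g_i)^{m-k},$$
$$\psi_i=R_i\prod_{j<i}(1-R_j)\quad(i<N),\qquad\psi_N=\prod_{j<N}(1-R_j).$$
The $\psi_i$ have degree $O(n)$, are nonnegative on $\Omega$, and sum to $1$. By Hoeffding's inequality, $\psi_i\le e^{-An}$ on $\Omega\setminus\Omega_i$. Hence on $\Omega$,
$$\Big|f-\sum_i\psi_iP_i\Big|\le C\sum_i|f-P_i|\mathbf 1_{\Omega_i}+C\varepsilon.$$
This proves (8.2), and with it Theorem 2 on $\Omega$. Corollary 3 follows as before.

**Ellipses.** Apply Theorem 1 to the convex set in (8.1), within its affine hull. The constant in Theorem 1 does not depend on the shape of that set, so
$$\mathcal E_{Cn}(f)_\infty\le C\sup_{\text{ellipses }e\subset\Omega}E_n(f)_{C(e)}.$$
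Theorem 2 on $\Omega$ now gives Theorem 1 on $\Omega$. ∎
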